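\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Cht}{Cht}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
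\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}

\title{Lefschetz operators on shtukas and the monodromy of Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of a split reductive group over a function field, with Langlands parameter $\rho$. We show that each Jacquet module of a local component $\pi_y$, of any depth, gives a parabolic reduction of $\rho$ at $y$ that is also stable under Arthur's nilpotent element. We define that element directly from $\rho$. It follows that the monodromy of $\rho$ at $y$ is bounded by the parameter of $\pi_y$, with equality if $\rho$ is elliptic, and that Arthur's nilpotent is bounded by the parameter of the Aubert dual of $\pi_y$. For parameters of Arthur type, the second relation bounds the monodromy from below. This extends a depth $0$ theorem of Salmon to all depths and corrects its elliptic case. The main step is a nonvanishing theorem for Lefschetz operators acting on cusp forms in the cohomology of shtukas.
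\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a split reductive group over the function field $K$ of a curve over $\F_q$. Using the cohomology of shtukas, V.~Lafforgue \cite{Laf} decomposed the space of cusp forms with central character of finite order according to semisimple parameters $\rho\colon W\to\hG(\overline{\mathbb{Q}}_\ell)$, where $W$ is the Weil group of $K$. Let $\pi$ be an irreducible subrepresentation of the summand of $\rho$. At every place $y$, the semisimplification of $\rho|_{W_y}$ is the parameter $\sigma_{\pi_y}$ of Genestier--Lafforgue and Fargues--Scholze \cite{GL,FS,LH1}. This compatibility says nothing about the unipotent part of inertia.

Salmon \cite[Theorem~1.1]{Sal2} studied the unipotent part in depth $0$. Suppose that $G$ has connected center, that $y$ is rational, and that $\pi_y$ contains the inflation of an irreducible representation $\zeta$ of $G(\F_q)$. His theorem states that $\rho$ is tame at $y$, and that a tame generator maps into the closure of a conjugacy class $\mathfrak{o}_\zeta$ defined by two-sided cells. It also states that the generator maps into $\mathfrak{o}_\zeta$ itself when $\rho$ is elliptic. This last assertion needs correction. An everywhere unramified cuspidal representation of $PGL_2$ has an elliptic parameter, and its component at $y$ contains both the trivial and the Steinberg representation of $PGL_2(\F_q)$, whose classes $\mathfrak{o}_\zeta$ differ. Thus an exact statement, or a lower bound, has to use more of $\pi_y$ than one vector. We give such statements with no condition on the depth, the place, or the center.

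We first fix notation. Put $\Lambda=\overline{\mathbb{Q}}_\ell$ and choose $\Lambda\cong\mathbb{C}$ in order to define weights and square roots. Let $\omega$ be the cyclotomic character. Frobenius elements are geometric, and parameters are normalized so that the character $|\cdot|$ has parameter $\omega$. Let $\g$ be the Lie algebra of the derived group of $\hG$, and put
\[
\mathfrak{l}_\rho=\{\xi\in\g : \Ad(\rho(\gamma))\xi=\omega(\gamma)^{-1}\xi\text{ for all }\gamma\in W\}.
\]
We say that $\rho$ is \emph{of Arthur type} if $\rho(\gamma)=\psi(\gamma,\mathrm{diag}(\omega(\gamma)^{-1/2},\omega(\gamma)^{1/2}))$ for some $\psi\colon W\times SL_2\to\hG$ whose restriction to $W$ is pure of weight $0$ on $\g$. Then $\mathfrak{l}_\rho$ contains the nilpotent element of Arthur's $SL_2$. Every cuspidal parameter is conjectured to be of Arthur type \cite{Art}, but we assume this only where we say so.

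\begin{theorem}\label{thm:main}
Let $\pi$ be a cuspidal representation attached to $\rho$, let $y$ be any place, and let $\xi\in\mathfrak{l}_\rho$. Let $P\subset G$ be a parabolic subgroup with Levi factor $M$, and let $\tau$ be an irreducible subquotient of the normalized Jacquet module $r_P(\pi_y)$. Then, after conjugating the pair $(\rho,\xi)$ by an element of $\hG$,
\[
\rho(W_y)\subset\hP,\qquad \xi\in\mathrm{Lie}\,\hP,
\]
and the resulting homomorphism $W_y\to\hM$ has semisimplification $\sigma_\tau$.
\end{theorem}

To translate this into monodromy, recall that $\sigma=\sigma_{\pi_y}$ lifts to a parameter $\varphi_{\pi_y}\colon W_y\times SL_2\to\hG$ with $\sigma(\gamma)=\varphi_{\pi_y}(\gamma,\mathrm{diag}(\omega(\gamma)^{1/2},\omega(\gamma)^{-1/2}))$. See \cite{GHS} in characteristic greater than $3$, and \cite[Theorem~B]{LH1} in general. The lift is the unique tempered one if $\pi_y$ is tempered, and is given by the Langlands classification otherwise. Let $e(\pi_y)$ and $f(\pi_y)$ be the images of the upper and lower nilpotent elements of $\mathfrak{sl}_2$, and let $\nu(\pi_y)$ be the Langlands exponent. The Aubert dual $\widehat{\pi}_y$ has the same semisimple parameter $\sigma$.

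Write $(\sigma,N)$ for the Frobenius-semisimple Weil--Deligne parameter of $\rho|_{W_y}$, and $Z(\sigma)$ for the centralizer of $\sigma$ in $\hG$. We measure real cocharacters with the Killing form. For a nilpotent element $n$, we write $\|n\|$ for the length of the neutral element of an $\mathfrak{sl}_2$-triple through $n$.

\begin{theorem}\label{thm:monodromy}
Let $\pi$ be a cuspidal representation attached to $\rho$, and let $y$ be any place.
\begin{enumerate}
\item We have $N\in\overline{Z(\sigma)\cdot e(\pi_y)}$ and $\mathfrak{l}_\rho\subset\overline{Z(\sigma)\cdot f(\widehat{\pi}_y)}$.
\item If $\rho$ is elliptic, then $N\in Z(\sigma)\cdot e(\pi_y)$.
\item If $\rho$ is of Arthur type, then
\[
2\|\nu(\widehat{\pi}_y)\|\le\|N\|\le\|e(\pi_y)\|.
\]
In particular, if inertia at $y$ has finite image under $\rho$, then $\widehat{\pi}_y$ is tempered.
\end{enumerate}
\end{theorem}

For instance, a single place with $e(\widehat{\pi}_y)=0$ forces $\mathfrak{l}_\rho=0$, so that an Arthur $SL_2$ for $\rho$ can only be trivial.

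The relations in (1) are the ones that B.~Xu's closure ordering conjecture predicts for an Arthur packet and its Aubert dual. That conjecture is proved for $p$-adic symplectic and odd orthogonal groups in \cite{HLLZ}, using the structure of the packets. We use no packets. Apart from \cite{Sal2} and its parahoric predecessor \cite{Sal1}, the explicit computations of inertia for general groups that we know of concern the semisimple parameter; see \cite{CF} and its account of Eteve's work. The role of Arthur's $SL_2$ at unramified places is the subject of work of Gaitsgory, Lafforgue and Raskin \cite{GLR,Ras} and of \cite{OAI1}. Ramified places of globally generic representations of exceptional groups are treated in \cite{OAI2}. Our proofs do not rely on these four papers.

Like Salmon, we study the annihilator of $\pi$ in the framed excursion algebra of \cite{LZ}. We enlarge this algebra by the Lefschetz operators, which should realize Arthur's nilpotent \cite{Art,AG,GLR}. Then $\pi$ has a support $Z_\pi$ in a scheme of pairs $(\phi,\xi)$. We bound $Z_\pi$ from above by working at $y$, and from below by working at other places. The lower bound is the following substitute for the hard Lefschetz theorem.

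\begin{theorem}\label{thm:lefschetz}
The support $Z_\pi$ contains $(\rho,\xi)$ for every $\xi\in\mathfrak{l}_\rho$.
\end{theorem}

Stacks of shtukas are not proper, so only Deligne's upper bound on weights is available. Salmon also appeals to this bound for his lower bound \cite[Section~6.2]{Sal2}. We use it at many unramified places at once. After Koszul duality, it says that the cohomology of shtukas is a complex of quasi-coherent sheaves in degrees $\ge0$. If $Z_\pi$ were too small, tensor nilpotence would then contradict the fact that $\pi$ is a direct summand of the space of automorphic functions.

Section~\ref{sec:framed} defines $Z_\pi$. Section~\ref{sec:eis} bounds the support of a geometric Eisenstein series on the Fargues--Fontaine curve. Section~\ref{sec:coherent} sets up the Koszul dual model at an unramified place, and Section~\ref{sec:annihilator} proves Theorem~\ref{thm:lefschetz}. Theorems~\ref{thm:main} and~\ref{thm:monodromy} are deduced in Section~\ref{sec:application}.

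\section{Framed excursion operators and Lefschetz operators}\label{sec:framed}

\subsection{Review of the cohomology of shtukas}

Choose a place $z\ne y$ and a lattice $\Xi$ in the center of $G(K_z)$ that acts trivially on $\pi$. All stacks of global shtukas are divided by $\Xi$. We put $\mathcal{A}=C_c^\infty(G(K)\backslash G(\mathbb{A})/\Xi,\Lambda)$, and recall that $\pi$ is a direct summand of $\mathcal{A}$. For a finite set $I$ and $V\in\Rep(\hG^I)$, let $H^j_{I,V}$ be the compactly supported cohomology of the geometric generic fiber of the stack of shtukas, with coefficients in the Satake sheaf $\cS_V$. When no level is specified we take the colimit over levels, so that $H^*_{I,1}=\mathcal{A}$.

\begin{theorem}[\cite{Laf,Xue1,Xue2,Xue3,Del}]\label{thm:xue}
Fix a level.
\begin{enumerate}
\item The cohomology sheaves are ind-lisse away from the level. The group $W^I$ acts on $H^j_{I,V}$, compatibly with Hecke operators, morphisms in $V$, and fusion.
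\item $H^j_{I,V}$ is finitely generated over the spherical Hecke algebra at any place outside the level.
\item For the diagonal action of $W$, the space $H^j_{I,V}$ is a union of finite-dimensional representations of weights $\le j$.
\end{enumerate}
Parts (1) and (2) also hold with coefficients in the ring of integers of a finite extension of $\mathbb{Q}_\ell$.
\end{theorem}

\subsection{Lefschetz operators}

Cup product with the first Chern class of the determinant line bundle of the adjoint representation gives maps $c_V\colon\cS_V\to\cS_V[2](1)$ on the local Hecke stack. We trivialize the Tate twist over $\overline{\F}_q$. The derived Satake equivalence \cite{BF} is monoidal and identifies $\mathrm{Ext}^*(\cS_V,\cS_{V'})$ with the equivariant polynomial maps $(\mathrm{Lie}\,\hG)^*\to\Hom(V,V')$. We use the following consequences.

There is a map $c\colon\cS_1\to\cS_{\g}[2]$ from which $c_V$ is obtained by convolving with $\cS_V$, on either side, and applying $\g\otimes V\to V$. The map $c\star c$ is symmetric. For each simple factor $\g_i$ of $\g$, the group $\Hom(\cS_1,\cS_{\g_i}[j])$ vanishes for $j<2$ and is spanned by the component of $c$ for $j=2$.

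Applying $c$ on an extra leg gives maps $H^j_{I,V}\to H^{j+2}_{I\cup\{0\},V\boxtimes\g}(1)$. These are $W^{I\cup\{0\}}$-equivariant, since they come from maps of sheaves on iterated shtukas that are compatible with partial Frobenius.

\subsection{The support of a cusp form}

Let $R$ be the coordinate ring of the affine scheme of pairs $(\phi,\xi)$, where $\phi$ is a homomorphism from the abstract group $W$ to $\hG$, and $\xi\in\g$ satisfies $\Ad(\phi(\gamma))\xi=\omega(\gamma)^{-1}\xi$. It is graded with $\xi$ in degree $2$. Put $H_{\Reg}=\bigoplus_VH^*_{\{0\},V}\otimes V^*$, summed over irreducible $V$, so that $H^*_{I,V}=(H_{\Reg}\otimes V)^{\hG}$.

Following \cite[Section~6]{LZ}, identify $H^*_{\{0,1\},\Reg\boxtimes V}$ with $H_{\Reg}\otimes\underline{V}$, where $\underline V$ is the underlying vector space. The operators $\gamma\in W$ and $c_V$ on the leg $1$ become matrices with entries in $\End(H_{\Reg})$. The entries commute, because operators on different legs commute. The matrices of $\gamma$ form a tensor automorphism and those of $c_V$ form a tensor derivation. Hence $H_{\Reg}$ is a graded $\hG$-equivariant $R$-module, and on each leg $\gamma$ acts through $\phi(\gamma)$ and $c_V$ acts through $\xi$. The action of $R$ commutes with $G(\mathbb{A})$. Its invariant elements of degree $0$ act by excursion operators.

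\begin{definition}
Let $R_\pi$ be the quotient of $R$ by the annihilator of $\pi\subset\mathcal{A}\subset H_{\Reg}$. The support of $\pi$ is $Z_\pi=\Spec R_\pi$.
\end{definition}

Every nonzero vector of $\pi$ has the same annihilator, and $Z_\pi$ is stable under $\hG$ and under scaling of $\xi$.

\begin{lemma}\label{lem:finite}
The algebra $R_\pi$ is finitely generated. For each $(\phi,\xi)\in Z_\pi(\Lambda)$, the semisimplification of $\phi$ is conjugate to $\rho$.
\end{lemma}

\begin{proof}
Choose $0\ne v\in\pi$. Multiplication by $v$ embeds the degree $0$ part of $R_\pi$ in the subspace of $H^0_{\Reg}$, at the level of $v$, that is killed by a maximal ideal of a spherical Hecke algebra. By Theorem~\ref{thm:xue}(2), the $\hG$-isotypic components of this subspace are finite-dimensional. The matrix entries of all the $\phi(\gamma)$ in a faithful representation lie in finitely many isotypic components. Together with the coordinates of $\xi$ they generate $R_\pi$. The second claim is the definition of $\rho$.
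\end{proof}

\section{Eisenstein series on the Fargues--Fontaine curve}\label{sec:eis}

\subsection{Review of Hecke operators}

Put $E=K_y$, and let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve of $E$. Let $D(\Bun_G)$ be the isogeny category of $\ell$-adically complete \'etale complexes \cite[Section~26]{Sch}, with scalars extended to $\Lambda$. For $V\in\Rep(\hG^I)$, the Hecke operator $T_V$ carries an action of $W_y^I$ that is compatible with fusion \cite[IX.2]{FS}.

Since $E$ has equal characteristic, the local Hecke stack at a geometric point of the space of legs is the analytification of the usual one. Constructible complexes pull back to it, compatibly with convolution \cite[Section~27]{Sch}. In particular we obtain $c_V\colon T_V\to T_V[2]$.

For $B,B'\in D(\Bun_G)$ put
\[
[B,B']=\bigoplus_{j,V}\Hom(B,T_VB'[j])\otimes V^*.
\]
These groups are cohomological in each variable. They are the morphisms of a category in which $T_VB\cong\underline{V}\otimes B$. Fix $\gamma_1,\dots,\gamma_n\in W_y$. The construction of Section~\ref{sec:framed} makes this category linear over $R_n=\cO(\hG^n\times\g)$.

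Let $P$ be a parabolic with Levi factor $M$ and opposite $P^-$. Let $\kappa$ be the sum of the roots in the unipotent radical of $P$, viewed also as a central cocharacter of $\hM$. Let $\Eis\colon D(\Bun_M)\to D(\Bun_G)$ be pullback to $\Bun_P$ followed by $!$-pushforward, without shift or twist; see \cite{HHS}. On the strata of trivial bundles it is unnormalized parabolic induction.

\begin{theorem}\label{thm:eis}
Let $\sigma\colon W_y\to\hM$ be semisimple, and suppose that the excursion operators act on $A\in D(\Bun_M)$ by the scalars given by $\sigma\cdot\kappa(\omega^{1/2})$. Let $Y\subset\hG^n\times\g$ be the closed set of conjugates of those $(g,\xi)\in(\hP^-)^n\times\mathrm{Lie}\,\hP^-$ for which $g$ and $(\sigma(\gamma_i))_i$ have the same image in $\hM^n/\!/\hM$. Then every element of $R_n$ that vanishes on $Y$ is nilpotent in $[\Eis A,\Eis A]$.
\end{theorem}

\subsection{The filtration by semi-infinite orbits}

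For a Borel subgroup the next lemma is \cite[Theorem~6.1]{Ham}. See \cite[Section~1.5]{Han} for the general expectation. Write $V=\bigoplus_dV(d)$ for the grading by $\kappa$.

\begin{lemma}\label{lem:filtration}
For $V\in\Rep(\hG^I)$ and any $A\in D(\Bun_M)$, the object $T_V\Eis A$ has a finite increasing filtration with graded pieces $\Eis(T_{V(d)}A)[-d]$. It is functorial in $V$, compatible with fusion, and $W_y^I$-equivariant, where the action on the graded pieces is twisted by $\kappa(\omega^{-1/2})$ on each leg.
\end{lemma}

\begin{proof}
Let $\mathcal{Z}$ classify modifications $\mathcal{E}_1\dashrightarrow\mathcal{E}_2$ with a $P$-structure on $\mathcal{E}_1$. Then $T_V\Eis A$ is the $!$-pushforward of $A\otimes\cS_V$ along $\mathcal{E}_2$. The map $\Hck^I_P\to\mathcal{Z}$ is bijective on geometric points. Let $d$ be the pairing of $\kappa$ with the total position of $\mathcal{E}_1$ relative to $\mathcal{E}_2$ in $\pi_1(M)$. By \cite[VI.3]{FS}, the loci $d\le d_0$ are open in $\mathcal{Z}$, and the loci $d=d_0$ are open and closed in $\Hck_P^I$. Excision gives the filtration.

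On a stratum, first push forward along $\Hck_P^I\to\Hck^I_M\times_{\Bun_M}\Bun_P$, the map that remembers $\mathcal{E}_2$. This replaces $\cS_V$ by its constant term. As in \cite[IX.7]{FS}, the constant term is $\cS_{V(d)}[-d]$ with the stated twist, compatibly with fusion. Objects with a $W_y^I$-action form a full triangulated subcategory of the complexes on $\Bun_G\times(\mathrm{Div}^1)^I$, so the whole filtration is equivariant.

Let us check the sign of $\kappa$ against our normalization. If the grading were given by $-\kappa$, the lemma would show that the normalized induction of the trivial representation of $M(E)$ has parameter $\sigma_1\cdot\kappa(\omega)$. By \cite[IX.7]{FS} its parameter is $\sigma_1$, and the two are not conjugate unless $P=G$.
\end{proof}

Choose a central cocharacter $\mu$ of $M$ that is positive on the unipotent radical of $P$. Let $V_m$ be the irreducible representation of $\hG$ of lowest weight $-m\mu$. Its lowest $\kappa$-weight is $-d_m$, where $d_m=m\langle\kappa,\mu\rangle$. The weight space is a line $L_m$, whose stabilizer is $\hP^-$ if $m\ge1$. Put $A_j=T_{L_j}A[d_j]$ for $j\ge0$. The first step of the filtration is a map
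\[
s_{j,m}\colon\Eis A_{j+m}\to T_{V_m}\Eis A_j.
\]
The corresponding open stratum is the locus where $\mathcal{E}_2$ lies in the cell $C_m=L^+P\cdot t^{m\mu}$ of the affine Grassmannian of $\mathcal{E}_1$. Since $t^{m\mu}L^+Pt^{-m\mu}\subset L^+P$, the map $\mathcal{E}_2$ identifies this stratum with $\Bun_P$.

\begin{lemma}\label{lem:relations}
Let $u\colon\hG^n\to\End(V_m)$ be an equivariant map, and let $z_u$ be the scalar by which $u((\sigma(\gamma_i))_i)$ acts on $L_m$. Regard $u$ as an endomorphism of $T_{V_m}$. Then
\[
u\circ s_{j,m}=z_u\,s_{j,m},\qquad c_{V_m}\circ s_{j,m}=0.
\]
\end{lemma}

\begin{proof}
The endomorphism $u$ is a composite $T_{V_m}\to T_V\to T_V\to T_{V_m}$ with $V\in\Rep(\hG^{n+1})$. The outer maps come from morphisms of representations of $\hG$, and the middle one is $(1,\gamma_1,\dots,\gamma_n)$. All three respect the filtration. On the lowest graded piece their composite is the excursion operator of $M$ attached to the function
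\[
(g_i)_i\mapsto u\bigl((g_i\,\kappa(\omega(\gamma_i)^{-1/2}))_i\bigr)\big|_{L_m}.
\]
Excursion operators commute with Hecke operators, so this one acts on $A_{j+m}$ by $z_u$.

On the open stratum, the determinant line bundle comes from a character of $P$. It is therefore pulled back from $\Bun_{\mathbb{G}_m}$, whose components are $[*/E^\times]$. The group $H^2(E^\times,\mathbb{Z}_\ell)$ is finite, so the Chern class vanishes in the isogeny category.
\end{proof}

\subsection{Coherent sheaves on the dual flag variety}

Let $\mathcal{B}$ be the flag variety of $\hG$. Let $\cO(-1)$ be the pullback to $\mathcal{B}$ of the tautological line bundle on $\hG/\hP^-\subset\mathbb{P}(V_1)$. Let $\Gamma$ be the cohomology of the flag variety of $M$.

\begin{proposition}\label{prop:Phi}
There is an exact $\Rep(\hG)$-linear functor $\Phi\colon D^b\Coh^{\hG}(\mathcal{B})\to D(\Bun_G)$ with $\Phi(\cO(-j))\cong\Gamma\otimes\Eis A_j$ for $j\ge0$. It takes the tautological map $\cO(-j-m)\to V_m\otimes\cO(-j)$ to a scalar multiple of $1\otimes s_{j,m}$.
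\end{proposition}

\begin{proof}
Fix one leg at a geometric point. Let $\mathbf{P}\subset L^+G$ be the preimage of $P$, and let $\mathbf{I}\subset\mathbf{P}$ be an Iwahori subgroup. A complex $\cK\in D^b_{\mathbf{P}}(\Gr)$ pulls back to $\mathcal{Z}$. Let $\Theta(\cK)$ be the $!$-pushforward of $A\otimes\cK$ along $\mathcal{E}_2$. Base change gives $\Theta(\cK\star\cS_V)\cong T_V\Theta(\cK)$, compatibly with tensor products.

The cell $C_j$ is an orbit of both $\mathbf{P}$ and $\mathbf{I}$. Let $\Delta_j$ be the extension by zero of $\Lambda[d_j]$ from $C_j$. Then $\Theta(\Delta_j)=\Eis A_j$. Convolution maps $C_j\mathbin{\widetilde\times}C_m$ isomorphically to $C_{j+m}$, which gives a map
\[
\beta_{j,m}\colon\Delta_{j+m}\to\Delta_j\star\cS_{V_m}
\]
with $\Theta(\beta_{j,m})=s_{j,m}$. The cell $C_{j+m}$ is open in the support of the target, and $\beta_{j,m}$ is an isomorphism over it. Hence $\beta_{j,m}$ spans the space of such maps in $D^b_{\mathbf{I}}(\Gr)$.

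Arkhipov and Bezrukavnikov construct a monoidal functor from $D^b\Coh^{\hG}(\mathcal{B})$ to the affine Hecke category \cite[Section~3]{AB}; see also \cite{Bez}. It takes representations to Gaitsgory's central sheaves $Z_V$, and dominant line bundles to the costandard sheaves of dominant translations. Conjugate it by duality of vector bundles and by Verdier duality, and adjust by an automorphism of $\hG$ so that $V$ again goes to $Z_V$. Pushing forward to $\Gr$ gives a $\Rep(\hG)$-linear functor $\mathcal{W}$ to $D^b_{\mathbf{I}}(\Gr)$ with $\mathcal{W}(\cO(-j))\cong\Delta_j$.

Let $\mathrm{Av}$ be pushforward along $\mathbf{I}\backslash\Gr\to\mathbf{P}\backslash\Gr$. It commutes with convolution on the right, and on $\mathbf{P}$-equivariant complexes it is naturally $\Gamma\otimes-$. Take $\Phi=\Theta\circ\mathrm{Av}\circ\mathcal{W}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eis}]
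Let $S=\bigoplus_mV_m^*$ be the homogeneous coordinate ring of $\hG/\hP^-$. An element of $R_n\otimes S_m$ defines a class in $[\Phi\cO(-j-m),\Phi\cO(-j)]$ for each $j\ge0$. The elements for which all these classes vanish form a homogeneous ideal $\mathfrak{a}$. By Lemma~\ref{lem:relations} and Proposition~\ref{prop:Phi}, a zero $(g,\xi,[v])\in\hG^n\times\g\times\hG/\hP^-$ of $\mathfrak{a}$ satisfies
\begin{equation}\label{eq:zero}
\xi v=0,\qquad u(g)v^m=z_uv^m\quad\text{for all }m\text{ and }u.
\end{equation}
Conjugate so that $v\in L_1$. Then $\xi\in\mathrm{Lie}\,\hP^-$, and taking $u(g)=g_i$ shows that $g\in(\hP^-)^n$.

Let $z\in\cO(\hM^n)^{\hM}$. Then $z\cdot v^m$ is an invariant section of $V_m\otimes\cO(m)$ on the closed subvariety $\hG\times^{\hP^-}(\hP^-)^n$ of $\hG^n\times\hG/\hP^-$. For $m\gg0$ it extends to the ambient variety by Serre vanishing, and the extension can be chosen invariant. It is then an equivariant map $u\colon\hG^n\to\End(V_m)$, and \eqref{eq:zero} gives $z(g)=z((\sigma(\gamma_i))_i)$. Therefore $(g,\xi)\in Y$.

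Now let $r\in R_n$ vanish on $Y$. By the Nullstellensatz, $r^aS_m\subset\mathfrak{a}$ for some $a$ and $m$. Consider the cohomological functor $h(X)=[\Phi\cO,\Phi X][1/r]$. Let $\mathcal{T}$ be the class of $X$ for which there is an $m$ such that
\[
h(S_m\otimes X(-j-m))\to h(X(-j))
\]
is zero for all $j\ge0$. It contains $\cO$, and is stable under tensoring with representations and with $\cO(-1)$. It is stable under cones because $S_mS_{m'}=S_{m+m'}$.

Starting from $X_0=\cO$, we can thus construct vector bundles $X_i\in\mathcal{T}$ and exact sequences
\[
0\to X_{i+1}\to S_{m_i}\otimes X_i(-m_i)\to X_i\to0
\]
for which $h(X_i)\to h(X_{i+1}[1])$ is injective. The composite $\cO\to X_i[i]$ vanishes for $i>\dim\mathcal{B}$. Hence $h(\cO)=0$, which proves the theorem.
\end{proof}

\section{A coherent model at unramified places}\label{sec:coherent}

\subsection{Review of the unipotent categorical correspondence}

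Let $x$ be a place with residue cardinality $q_x$. From here on derived categories are stable $\infty$-categories, $\Coh$ is the bounded derived category of coherent sheaves, and equations define derived zero loci.

Let $\mathcal{H}=D^b_c(\mathbf{I}\backslash LG/\mathbf{I})$ over $\overline{\F}_q$. Let $\Cht^{\mathrm{loc}}$ and $\Isoc$ be the quotients of $LG$ by $q_x$-Frobenius conjugation under $\mathbf{I}$ and under $LG$. The map $\Cht^{\mathrm{loc}}\to\Isoc$ is ind-proper. The category $\Shv(\Isoc)$ is the colimit, under proper pushforward, of the categories of sheaves on its \v{C}ech nerve \cite{Zhu}. Pullback followed by pushforward gives $\Ch\colon\mathcal{H}\to\Shv(\Isoc)$. Using $L^+G$ instead of $\mathbf{I}$ gives a functor $\Ch_0$ on the spherical category. The objects $\Ch(1)$ and $\Ch_0(1)$ are the compact inductions of the trivial representation from the Iwahori and the hyperspecial subgroup. In particular $R\End(\Ch(1))$ is the Iwahori--Hecke algebra, and $\Ch_0(1)$ is a summand of $\Ch(1)$.

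On the dual side put
\[
\cX=\{(g,N)\in\hG\times\mathrm{Lie}\,\hG:\Ad(g)N=q_x^{-1}N\}/\hG.
\]
Let $\cO_0$ be the structure sheaf of the substack $\hG/\hG$ where $N=0$. The coherent Springer sheaf $\Spr$ is the pushforward of the structure sheaf of the analogous stack of pairs in $\widehat{B}\times\widehat{\mathfrak{n}}$ modulo $\widehat{B}$. Let $\mathrm{St}=(\widetilde{\mathcal{N}}\times_{\mathrm{Lie}\,\hG}\widetilde{\mathcal{N}})/\hG$ be the Steinberg stack, and let $\widetilde{\cX}\subset(\hG\times\widetilde{\mathcal{N}})/\hG$ be cut out by the equation of $\cX$. There is a projection $b\colon\widetilde{\cX}\to\cX$, and a map $a\colon\widetilde{\cX}\to\mathrm{St}$ that sends $(g,\widetilde{N})$ to $(g\widetilde{N},q_x^{-1}\widetilde{N})$.

\begin{theorem}[Bezrukavnikov \cite{Bez}, Zhu {\cite[Sections~4 and~5]{Zhu}}]\label{thm:zhu}
There is a monoidal equivalence $\mathcal{H}\cong\Coh(\mathrm{St})$ taking $Z_V\star-$ to $V\otimes-$. Its Frobenius trace identifies the thick subcategory of $\Shv(\Isoc)$ generated by the image of $\Ch$ with $\Coh(\cX)$. Under this identification:
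\begin{enumerate}
\item $\Ch=b_*a^!$, so that $\Ch(Z_V\star\cK)=V\otimes\Ch(\cK)$;
\item the automorphism of $\Ch(Z_V\star\cK)$ given by partial Frobenius on the factor $Z_V$ is the tautological automorphism $g$ of $V$;
\item $\Ch(1)=\Spr$ and $\Ch_0(1)=\cO_0$.
\end{enumerate}
\end{theorem}

The coherent side of the trace is also computed in \cite{BCHN}. Zhu normalizes sheaves by $!$-pullback and we use $*$-pullback. Verdier duality and Serre duality translate between the two conventions, up to the Chevalley involution.

On the derived zero locus of a section of a vector bundle $\mathcal{V}$ over a smooth stack, there is a natural cohomology operator $\cG\to\mathcal{V}\otimes\cG[2]$; see \cite{AG}. Write $\eta\colon\cG\to\g\otimes\cG[2]$ for its component along $\g$ on $\cX$.

\begin{lemma}\label{lem:chern}
There are isomorphisms $\Ch_0(\cS_V)\cong V\otimes\cO_0$, functorial in $V$, under which Frobenius acts by $g$ and $\eta$ is induced by $a_xc$. Here $a_x$ is an endomorphism of $\g$ that is scalar on each simple factor.
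\end{lemma}

\begin{proof}
Let $p^*$ be pullback from the spherical category to $\mathcal{H}$, and put $\mathbf{e}=p^*\cS_1$, so that $p^*\cS_V=Z_V\star\mathbf{e}$. The stack $\Cht^{\mathrm{loc}}$ is a $G/B$-bundle over its spherical version. Hence $\Ch(p^*\cK)=\Ch_0(\cK)\otimes H^*(G/B)$, naturally in $\cK$, and
\[
\Ch_0(\cS_V)\otimes H^*(G/B)\cong V\otimes\cO_0\otimes H^*(G/B).
\]
Comparing amplitudes shows that $\Ch_0(\cS_V)$ is a sheaf in degree $0$. Taking cohomology sheaves in degree $0$ gives the isomorphism, and Theorem~\ref{thm:zhu}(2) gives the claim about Frobenius.

The equations of $\mathrm{St}$ and of $\cX$ both pull back to the equation of $\widetilde{\cX}$. So $b_*a^!$ commutes with the cohomology operators, and $\eta$ on $\Ch(\mathbf{e})$ comes from a map $\mathbf{e}\to p^*\cS_{\g}[2]$ in $\mathcal{H}$. By the Leray--Hirsch theorem and the vanishing recalled in Section~\ref{sec:framed}, every such map has the form $p^*(a_xc)$. Convolve with $Z_V$ and restrict to the degree $0$ summand.
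\end{proof}

\subsection{Koszul duality}

Fix a semisimple $s\in\hG$ with centralizer $H$. Let $\TT$ be the local ring of $H^\circ/\!/H$ at $s$. For the rest of this section we base change all stacks and sheaves along $\cO(\hG)^{\hG}\to\TT$, without changing notation. By Luna's slice theorem, $\hG/\hG$ becomes $H^\circ/H$.

Let $V_\pm\subset\g$ be the eigenspaces of $\Ad(s)$ for $q_x^{\pm1}$. They are dual to each other. The operator $\Ad(g)-q_x^{-1}$ is now invertible on the other eigenspaces, so $\cX$ is the kernel of this operator on $V_-$. Put
\[
\cY=\{(g,\xi)\in H^\circ\times V_+:\Ad(g)\xi=q_x\xi\}/H=\{(g,\xi)\in\hG\times\g:\Ad(g)\xi=q_x\xi\}/\hG.
\]
The equation says that $gs^{-1}$ fixes $\xi$. Since $H$ has finitely many orbits on $V_+$, the stack $\cY$ has the expected dimension and is classical. We call $\xi$ \emph{generic} if it lies in the open orbit, that is, if $[\mathrm{Lie}\,H,\xi]=V_+$.

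After the base change, a Borel subgroup containing $g$ contains $s$. Thus $\Spr=\bigoplus_\chi\Spr_\chi$, where $\chi$ runs over the $H$-orbits of Borel subgroups containing $s$. Let $\cY_\chi$ be the derived stack, modulo $H$, of triples $(B',g,\xi)$ with $B'\in\chi$, $g\in B'\cap H$, $\xi\in V_+\cap\mathfrak{b}'$ and $\Ad(g)\xi=q_x\xi$. Let $\mathcal{R}_\chi\in\Coh(\cY)$ be the pushforward of its structure sheaf.

The element $s$ acts on an irreducible representation $U$ of $H$ by a scalar of absolute value $q_x^{w/2}$. We call $w$ the weight of $U$ and write $w(U)$ for its integer part. Define
\[
\KK(\cG)=\bigoplus_UR\Hom_{\cX}(\cG,U\otimes\cO_0)[w(U)]\otimes U^*.
\]
This is an $H$-equivariant module over the algebra $\KK(\cO_0)$, in which only even integral weights occur. The next lemma is a case of linear Koszul duality \cite{MR}.

\begin{lemma}\label{lem:koszul}
We have $\KK(\cO_0)=\cO_{\cY}$, where $g$ is the tautological automorphism and $\xi$ is $\eta$. As a module over this algebra, $\KK(\Spr_\chi)=\mathcal{R}_\chi$.
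\end{lemma}

\begin{proof}
Let $\mathcal{E}$ be a complex of vector bundles in degrees $0$ and $1$ on a smooth stack, with derived kernel $\cX_{\mathcal{E}}$. Let $\mathcal{E}'$ be a subcomplex of subbundles. The Koszul resolution gives
\[
R\mathcal{H}om_{\cX_{\mathcal{E}}}(\cO_{\cX_{\mathcal{E}'}},\cO_0)=\Sym((\mathcal{E}/\mathcal{E}')[-1])
\]
as a module over $R\mathcal{E}nd(\cO_0)=\Sym(\mathcal{E}[-1])$, whose generators of degree $2$ are the cohomology operators. Take $\mathcal{E}=[V_-\to V_-]$ with differential $\Ad(g)-q_x^{-1}$. The shift by weights turns $\Sym(\mathcal{E}[-1])$ into $\Sym(\mathcal{E}[1])$, which is the Koszul complex of $\cY$.

For $\Spr_\chi$, apply the formula over $(B'\cap H)/(B'\cap H)$ with $\mathcal{E}'=[V_-\cap\mathfrak{b}'\to V_-\cap\mathfrak{b}']$. The annihilator of $V_-\cap\mathfrak{b}'$ in $V_+$ is $V_+\cap\mathfrak{b}'$, so we obtain the structure sheaf of $\cY_\chi$. The map to $H^\circ/H$ is proper with trivial relative dualizing complex. Grothendieck duality completes the proof.
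\end{proof}

In the next lemma we take products of these stacks over a finite set of places. We write $\Spr$ and $\cO_0$ for the external products, and $w(\boxtimes U_x)=\sum_xw(U_x)$.

\begin{lemma}\label{lem:complete}
Let $\cF\colon\bigotimes_x\Coh(\cX_x)\to D(\Lambda)$ be an exact linear functor with $\cF(U\otimes\Spr)\in D^{\ge w(U)}$ for all irreducible $U$. Then
\[
\cM=\bigoplus_U\cF(U\otimes\cO_0)[w(U)]\otimes U^*
\]
is a quasi-coherent complex on $\prod_x\cY_x$ in degrees $\ge0$. For $\cG$ in the thick subcategory generated by $\Spr$, the evaluation map $\cF(\cG)\to R\Hom(\KK(\cG),\cM)$ is an isomorphism.
\end{lemma}

\begin{proof}
The first claim holds because $\cO_0$ is a summand of $\Spr$. The evaluation map is tautologically an isomorphism for the objects $U\otimes\cO_0$. Since $H^\circ$ is smooth and affine, these generate all coherent complexes supported on $N=0$.

Let $\mathrm{Kos}_n$ be the tensor product, over the places, of the Koszul complexes of $\Sym^n(V_-^*)\otimes\cO\to\cO$. Then $\Spr\otimes\mathrm{Kos}_n$ is supported on $N=0$. The fiber of $\Spr\to\Spr\otimes\mathrm{Kos}_n$ is an iterated extension of objects $U\otimes\Spr[i-1]$ with $i\ge1$ and $w(U)=2ni$. On such an object, $\cF$ lies in degrees $\ge2ni-i+1\ge2n$. Its image under $\KK$ is $U^*\otimes\KK(\Spr)[2ni-i+1]$. If $\KK(\Spr)$ lies in degrees $\le d$, the target of the evaluation map for this object lies in degrees $\ge2n-d$. Letting $n\to\infty$ proves the claim for $\Spr$, and hence for every $\cG$.
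\end{proof}

\subsection{A test complex}

Return to one place. Call $\chi$ \emph{degenerate} if $V_+\cap\mathfrak{b}'$ contains no generic element for $B'\in\chi$. By Lemma~\ref{lem:koszul}, the unit section of $\mathcal{R}_\chi$ is a map $\Spr_\chi\to\cO_0$. Put
\[
X=\mathrm{cone}\Bigl(\bigoplus_{\chi\text{ degenerate}}\Spr_\chi\to\cO_0\Bigr).
\]

\begin{lemma}\label{lem:test}
\begin{enumerate}
\item The map $\KK(X)\to\cO_{\cY}$ pulls back to zero at every field-valued point $(g,\xi)$ of $\cY$ at which $\xi$ is not generic.
\item Let $L$ be a simple finite-dimensional $\End(\Spr)$-module. Let $\cF_L$ be the exact functor on the thick subcategory generated by $\Spr$ with $\cF_L(\Spr)=L$. Then $\cF_L(\cO_0)\to H^0\cF_L(X)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may extend the field. It suffices to lift the point to $\cY_\chi$ for a degenerate $\chi$, since evaluation at the point then factors through $\cO_{\cY}\to\mathcal{R}_\chi$.

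Choose an $\mathfrak{sl}_2$-triple through $\xi$ with neutral element $h\in\mathrm{Lie}\,H$. Let $\lambda$ be the real cocharacter defined by the weights of $s$; it is centralized by $H$. Let $Q$ and $Q'$ be the parabolic subgroups of $\hG$ defined by $h-\lambda\ge0$ and by $h\ge0$. They have the same intersection with $H$. This intersection contains $s$ and the stabilizer of $\xi$ in $H$, so it contains $g$. The element $\xi$ lies in $\mathrm{Lie}\,Q$ and in the nilradical of $\mathrm{Lie}\,Q'$. Choose a Borel subgroup of the connected group $Q\cap Q'$ containing $g$. Its Lie algebra contains $\xi$. Enlarge it to a Borel subgroup $B'$ of $Q$.

Then $V_+\cap\mathfrak{b}'$ lies in the part of $V_+$ of $h$-weights $\ge2$. That part equals $[\mathrm{Lie}(H\cap Q'),\xi]$, so it lies in the closure of the orbit of $\xi$. Hence the orbit of $B'$ is degenerate.

(2) Suppose that $\cF_L(\Spr_\chi)\to\cF_L(\cO_0)$ is nonzero. Since $L$ is simple, it is generated by its summand $\cF_L(\cO_0)$. So some composite $\cO_0\to\Spr_\chi\to\cO_0$ acts nontrivially on $\cF_L(\cO_0)$. The local ring $\End(\cO_0)=\TT$ acts there through its residue field, so this composite is a unit. Then $\cO_{\cY}$ is a summand of $\mathcal{R}_\chi$. If $\chi$ is degenerate this is impossible, because $\mathcal{R}_\chi$ vanishes at $(s,\xi)$ for generic $\xi$.
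\end{proof}

\section{The annihilator of a cusp form}\label{sec:annihilator}

\subsection{Shtukas with legs at many places}

Fix $0\ne v\in\pi$, and a level $J$ that fixes $v$ and is hyperspecial outside a finite set $\Sigma\supset\{y,z\}$. For $x\notin\Sigma$ we apply Section~\ref{sec:coherent} with $s$ the semisimple part of $\rho(\Frob_x)$, and we add a subscript $x$ to the notation.

Let $S$ be a finite set of places outside $\Sigma$. Let $\Cht_S$ be the stack of shtukas with level $J$ away from $S$, with Iwahori structures at $S$, and with one leg at a fixed geometric point above each $x\in S$. Restriction to formal disks maps $\Cht_S$ to $\prod_x\Cht_x^{\mathrm{loc}}$.

By Beauville--Laszlo gluing, a quasi-isogeny of the local shtukas extends uniquely to a quasi-isogeny of global shtukas that is an isomorphism away from $S$. So chains of such quasi-isogenies form a simplicial stack that is cartesian over the \v{C}ech nerve of $\prod_x\Cht_x^{\mathrm{loc}}\to\prod_x\Isoc_x$. On each term, pull sheaves back and apply $R\Gamma_c$. By proper base change these functors are compatible with pushforward along the simplicial maps. They therefore descend to a functor on $\bigotimes_x\Shv(\Isoc_x)$, and we restrict it to an exact functor $\cF$ on $\bigotimes_x\Coh(\cX_x)$. For the moment, no base change to $\TT_x$ is made.

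\begin{proposition}\label{prop:values}
Let $V=\boxtimes_{x\in S}V_x$, and let $J'\subset J$ be the level with Iwahori subgroups at $S$.
\begin{enumerate}
\item $\cF(\Spr)=\mathcal{A}^{J'}$ in degree $0$, with its action of the Iwahori--Hecke algebras.
\item $H^j\cF(V\otimes\Spr)$ is $H^j_{S,V}$ at level $J'$. The tautological automorphism $g_x$ acts by a Frobenius element at $x$ in the factor $x$ of $W^S$.
\item $H^j\cF(V\otimes\cO_0)$ is $H^j_{S,V}$ at level $J$. Here $g_x$ acts in the same way, and $\eta_x$ acts by $a_xc$.
\end{enumerate}
\end{proposition}

\begin{proof}
The locus of trivial modifications in $\Cht_S$ is $G(K)\backslash G(\mathbb{A})/J'\Xi$, and the quasi-isogenies between its points are the Hecke correspondences. This proves (1).

By Theorem~\ref{thm:zhu}, $\cF(V\otimes\Spr)=R\Gamma_c(\Cht_S,\boxtimes_xZ_{V_x})$. The coefficients are the iterated nearby cycles of $\cS_V$. At parahoric level, the canonical map from the cohomology of these nearby cycles to the nearby cycles of the cohomology is an isomorphism; see \cite[Theorem~5.2]{Sal1}, \cite[Section~4.4]{Sal2} and \cite{EX}. That map commutes with partial Frobenius, which proves (2). Part (3) follows from Lemma~\ref{lem:chern} and Theorem~\ref{thm:xue}(1).
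\end{proof}

Letting the level away from $S$ vary shows that $\cF$ takes values in complexes of modules over the spherical Hecke algebra $\TT^S$ away from $\Sigma\cup S$. Let $\mathfrak{m}\subset\TT^S$ be the maximal ideal of $v$. We now make the base changes to the $\TT_x$, and localize at the maximal ideal $\mathfrak{n}$ of $\TT^S\otimes\bigotimes_x\TT_x$ defined by $\mathfrak{m}$ and the $s_x$. We still write $\cF$ for the resulting functor.

\begin{proposition}\label{prop:weights}
We have $\cF(U\otimes\Spr)\in D^{\ge w(U)}$ for every irreducible representation $U=\boxtimes U_x$ of $\prod_xH_x$.
\end{proposition}

\begin{proof}
Choose $V_x\in\Rep(\hG)$ containing $U_x$ as a summand. Suppose that $Q=H^j\cF(U\otimes\Spr)$ is nonzero. It is a summand of $H^j\cF(V\otimes\Spr)$, so it is finitely generated by Theorem~\ref{thm:xue}(2). Hence $Q/\mathfrak{n}Q\ne0$. By the Cayley--Hamilton theorem, the only eigenvalue of $g_x$ on $Q/\mathfrak{n}Q$ is the scalar $s_x|_{U_x}$. Moreover $Q/\mathfrak{n}Q$ is a quotient of the finite-dimensional $W^S$-module $\overline{H}=H^j_{S,V}/\mathfrak{m}H^j_{S,V}$, taken at level $J'$. So $\overline{H}$ has an irreducible subquotient $\boxtimes\theta_x$ such that $\Frob_x$ has the eigenvalue $s_x|_{U_x}$ on $\theta_x$.

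We claim that $\theta_x$ is a constituent of $V_x\circ\rho$. An element $\alpha\in\Lambda[W]$ acts in the factor $x$ through the matrix $V_x(\phi(\alpha))$. So it satisfies the characteristic polynomial of that matrix, whose coefficients are excursion operators. Each character of the excursion algebra on $\overline{H}$ comes from a continuous semisimple parameter with the same Satake parameters as $\rho$ \cite{Xue1}. By the Chebotarev theorem, its composite with $V_x$ is $V_x\circ\rho$. Thus the kernel of $V_x\circ\rho$ in $\Lambda[W]$ acts on $\theta_x$ by nilpotent operators, hence by zero. This proves the claim.

It follows that $\theta_x$ is unramified at $x$, and it is pure by \cite{LLaf}. Its weight is therefore the weight of $U_x$. Restricting $\boxtimes\theta_x$ to the diagonal and applying Theorem~\ref{thm:xue}(3) gives $w(U)\le j$.
\end{proof}

\subsection{Tensor nilpotence}

The next lemma is a variant, for sequences of maps, of the tensor nilpotence theorem of Hopkins, Neeman and Thomason \cite{Tho}.

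\begin{lemma}\label{lem:nilpotence}
Let $B$ be a noetherian ring. For $i\ge1$ let $\alpha_i\colon C_i\to B$ be a map in $D(B)$, where $C_i$ is bounded above with finitely generated cohomology. Suppose that each $\alpha_i$ becomes zero over each residue field. Then $\alpha_1\otimes\dots\otimes\alpha_n=0$ for some $n$.
\end{lemma}

\begin{proof}
Consider the complexes $C$ such that for every $i$ there is $n\ge i$ with $\alpha_i\otimes\dots\otimes\alpha_n\otimes\mathrm{id}_C=0$. They form a thick subcategory. It suffices to show that it contains $B/\mathfrak{p}$ for each prime $\mathfrak{p}$. By noetherian induction, we may assume that it contains the finitely generated modules with smaller support.

The map $\alpha_i\otimes B/\mathfrak{p}$ vanishes at the generic point, so it is killed by some $t\notin\mathfrak{p}$. It therefore factors through $(B/(\mathfrak{p},t))[-1]$. By induction, $\alpha_{i+1}\otimes\dots\otimes\alpha_n$ kills this complex for large $n$.
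\end{proof}

\subsection{Proof of Theorem~\ref{thm:lefschetz}}

For $x\notin\Sigma$, the invariant functions of $\phi(\Frob_x)$ act on $v$ by spherical Hecke operators \cite{Laf}. So they are constant on $Z_\pi$, with the values they take at $s_x$. We obtain maps
\[
j_x\colon Z_\pi/\hG\to\cY_x,\qquad(\phi,\xi)\mapsto(\phi(\Frob_x),a_x\xi).
\]

\begin{proposition}\label{prop:generic}
For all but finitely many $x$, the image of $j_x$ meets the generic locus of $\cY_x$.
\end{proposition}

\begin{proof}
Suppose this fails for infinitely many $x$. By Lemma~\ref{lem:test}(1), the corresponding maps $Lj_x^*\KK(X_x)\to\cO$ vanish over every residue field of $Z_\pi$. By Lemmas~\ref{lem:finite} and~\ref{lem:nilpotence}, their tensor product over some finite set $S$ vanishes. It also vanishes equivariantly, because $\hG$ is reductive. Put $j=(j_x)_{x\in S}$, which is an affine morphism, and $X=\boxtimes_{x\in S}X_x$. By adjunction,
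\begin{equation}\label{eq:vanish}
\text{the composite }\KK(X)\to\cO\to j_*\cO_{Z_\pi/\hG}\text{ is zero on }\textstyle\prod_{x\in S}\cY_x.
\end{equation}

Form $\cF$ for this $S$. By Proposition~\ref{prop:weights}, Lemma~\ref{lem:complete} applies and gives a complex $\cM$ in degrees $\ge0$. The vector $v\in H^0\cF(\cO_0)$ is a map $\cO\to\cM$, and it factors through $H^0(\cM)\to\cM$.

By Proposition~\ref{prop:values}(3) and Lemma~\ref{lem:koszul}, the sheaf $\bigoplus_iH^i(\cM)$ is the one whose sections with coefficients in $V$ are the localizations of $H^*_{S,V}=(H_{\Reg}\otimes V)^{\hG}$ at level $J$. The coordinates of $\cY_x$ act through $\phi(\Frob_x)$ and $a_x\xi$. The sections of $j_*\cO_{Z_\pi/\hG}$ with coefficients in $V$ are $(R_\pi\otimes V)^{\hG}$. So the inclusion $R_\pi v\subset H_{\Reg}$ gives a map of sheaves $j_*\cO_{Z_\pi/\hG}\to\bigoplus_iH^i(\cM)$ that sends $1$ to $v$. Projecting to $H^0(\cM)$, we see that $v\colon\cO\to\cM$ factors through $j_*\cO_{Z_\pi/\hG}$. By \eqref{eq:vanish} and Lemma~\ref{lem:complete}, the image of $v$ in $H^0\cF(X)$ is zero.

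On the other hand, $\pi$ is a direct summand of $\mathcal{A}$. So there is a map of Hecke modules $\cF(\Spr)\to\bigotimes_xL_x$ that does not kill $v$, where $L_x$ is the simple module of Iwahori-fixed vectors in $\pi_x$. It induces a map $\cF(X)\to\bigotimes_x\cF_{L_x}(X_x)$. By Lemma~\ref{lem:test}(2) and the K\"unneth formula, the image of $v$ there is nonzero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lefschetz}]
The generic locus is open and $Z_\pi$ has finite type. So there are a place $x$ and a point $(\phi,\xi)\in Z_\pi(\Lambda)$ for which $a_x\xi$ is generic. Working on each simple factor, we see that $\xi$ is generic too. Equivalently,
\begin{equation}\label{eq:coker}
\phi(\Frob_x)\text{ does not have the eigenvalue }q_x\text{ on }\g/[\g,\xi].
\end{equation}

The homomorphism $\phi$ takes values in the stabilizer $D$ of the subspace $\Lambda\xi$. The set of $\phi'$ with $(\phi',\xi)\in Z_\pi$ is closed. It is stable under conjugation by $D$, because $Z_\pi$ is stable under scaling of $\xi$. The Jacobson--Morozov cocharacter of $\xi$ contracts $D$ to a reductive subgroup $D_0$. We may therefore replace $\phi$ by its projection to $D_0$, and then by a semisimplification inside $D_0$. These operations preserve \eqref{eq:coker}. Now the image of $\phi$ has reductive Zariski closure, so by Lemma~\ref{lem:finite} we may assume $\phi=\rho$.

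By \eqref{eq:coker}, the semisimple representation $\g/[\g,\xi]$ of $W$ does not contain $\omega^{-1}$. Hence $\ad(\xi)\colon\g^{\rho(W)}\to\mathfrak{l}_\rho$ is surjective. So the orbit of $\xi$ under the centralizer of $\rho$ is dense in $\mathfrak{l}_\rho$. The theorem follows because $Z_\pi$ is closed and $\hG$-stable.
\end{proof}

\section{Application to the Langlands correspondence}\label{sec:application}

\subsection{Proof of Theorem~\ref{thm:main}}

We pass from $\Bun_G$ to global shtukas using the Igusa stack of Li-Huerta. Fix a level $J^y$ away from $y$ that is hyperspecial or pro-$p$ at each place. Let $O$ be the ring of integers of a large finite extension of $\mathbb{Q}_\ell$. Let $i_1$ be the open embedding of $[*/G(E)]$ in $\Bun_G$.

\begin{theorem}[{\cite[Theorems~D and~E]{LH2}}]\label{thm:igusa}
There is an $\ell$-adically complete complex $\mathcal{I}$ of $O$-modules on $\Bun_G$ with the following property. For every $a$, the cohomology of $i_1^*T_V(\mathcal{I}/\ell^a)$ is the cohomology $H^*_{I,V}$ of shtukas with coefficients in $O/\ell^a$, with level $J^y$ and infinite level at $y$. The identification is $G(E)\times W_y^I$-equivariant.
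\end{theorem}

Here we have taken invariants at the other places of the level and divided by $\Xi$. The identification is base change in the cartesian square of \cite[Theorem~D]{LH2}, applied to a sheaf pulled back from the local Hecke stack. It is natural in that sheaf, so it respects morphisms in $V$, fusion, and the maps $c_V$.

\begin{proposition}\label{prop:upper}
Let $P$ and $\tau$ be as in Theorem~\ref{thm:main}. Every $(\phi,\xi)\in Z_\pi(\Lambda)$ has a conjugate such that $\phi(W_y)\subset\hP$, $\xi\in\mathrm{Lie}\,\hP$, and the projection of $\phi|_{W_y}$ to $\hM$ has semisimplification $\sigma_\tau$.
\end{proposition}

\begin{proof}
The parameter $\sigma_\tau$ depends only on the infinitesimal character of $\tau$. So we may assume that $\tau$ is a subrepresentation of $r_P(\pi_y)$. Second adjointness then gives a surjection from the normalized induction $i_{P^-}(\tau)$ to $\pi_y$. For a suitable $J^y$ we obtain a nonzero map $u\colon i_{P^-}(\tau)\to\pi^{J^y}$.

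Let $\tau_O$ be the $O[M(E)]$-submodule of $\tau\otimes\delta_{P^-}^{1/2}$ generated by a nonzero vector in a model over $O[1/\ell]$. Its unnormalized induction $\Pi$ is finitely generated, by integral second adjointness \cite{DHKM}. After scaling, $u$ therefore maps $\Pi$ to $O$-valued functions. Let $A$ be the $\ell$-adic completion of the extension by zero of $\tau_O$ to $\Bun_M$. By Theorem~\ref{thm:igusa}, $u$ defines a map $\Eis A\to\mathcal{I}$, where $\Eis$ is formed for $P^-$.

Fix $\gamma_1,\dots,\gamma_n\in W_y$, and apply Theorem~\ref{thm:eis} to $P^-$ and $\sigma_\tau$. If $r\in R_n$ vanishes on $Y$, then $r^mu=0$ in $[\Eis A,\mathcal{I}]$ for some $m$. Take $0\ne v\in u(\Pi)$. After we clear denominators, each component $v'$ of $r^mv$ is an integral cohomology class at a fixed level, which we take to be pro-$p$ at $y$. It vanishes with coefficients in $O/\ell^a$ for every $a$, so it is divisible by every power of $\ell$. By Theorem~\ref{thm:xue}(2) and Krull's intersection theorem, $v'$ is killed by $1+\ell t$ for some $t$ in an integral spherical Hecke algebra. But $t$ acts on $v$, and hence on $v'$, by a scalar in $O$. So $v'=0$.

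Thus $Z_\pi(\Lambda)$ maps into $Y$. Given $(\phi,\xi)\in Z_\pi(\Lambda)$, the points of $\hG/\hP$ that satisfy the conclusion for $\gamma_1,\dots,\gamma_n$ form a nonempty closed set. These sets decrease as the tuple grows, so they have a common point. At that point, the projection of $\phi|_{W_y}$ to $\hM$ has the same invariants as $\sigma_\tau$ on all finite tuples. Its semisimplification is therefore $\sigma_\tau$ \cite[Proposition~11.7]{Laf}.
\end{proof}

By Theorem~\ref{thm:lefschetz}, the proposition applies to $(\rho,\xi)$ for every $\xi\in\mathfrak{l}_\rho$. This proves Theorem~\ref{thm:main}. \qed

\subsection{The closure relations}

Let $\g(\omega^{\pm1})$ be the subspace of $\g$ on which $\sigma$ acts by $\omega^{\pm1}$. Then $N\in\g(\omega)$ and $\mathfrak{l}_\rho\subset\g(\omega^{-1})$. In the situation of Theorem~\ref{thm:main}, the Frobenius-semisimple Weil--Deligne parameter of $\rho|_{W_y}$ takes values in $\hP$. After a further conjugation by $\hP$ we may therefore assume
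\begin{equation}\label{eq:WD}
\sigma=\sigma_\tau,\qquad N\in\g(\omega)\cap\mathrm{Lie}\,\hP,\qquad\xi\in\g(\omega^{-1})\cap\mathrm{Lie}\,\hP.
\end{equation}

\begin{lemma}\label{lem:dense}
Let $\pi'$ be the Langlands quotient of $i_P(\tau)$, and take $\sigma=\sigma_\tau$. Then
\[
\g(\omega)\cap\mathrm{Lie}\,\hP^-\subset\overline{Z(\sigma)\cdot e(\pi')},\qquad
\g(\omega^{-1})\cap\mathrm{Lie}\,\hP\subset\overline{Z(\sigma)\cdot f(\pi')}.
\]
\end{lemma}

\begin{proof}
Under $\varphi_{\pi'}$, the space $\mathrm{Lie}\,\hP^-$ is a sum of representations $\theta\omega^{-b}\boxtimes\Sym^a$, with $\theta$ bounded and irreducible and $b\ge0$. A vector in such a summand on which $\sigma$ acts by $\omega$ has $SL_2$-weight $2+2b>0$. So it is the image under $\ad e(\pi')$ of a $\sigma$-invariant vector. Hence the orbit of $e(\pi')$ under $Z(\sigma)\cap\hP^-$ is dense in $\g(\omega)\cap\mathrm{Lie}\,\hP^-$. The second inclusion follows by reversing all signs.
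\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}(1)]
Write $\pi_y$ as the Langlands quotient of $i_P(\tau)$. Then $\tau$ occurs in $r_{P^-}(\pi_y)$. Applying \eqref{eq:WD} to $P^-$ and using Lemma~\ref{lem:dense} gives the claim about $N$.

Next write $\widehat{\pi}_y$ as the Langlands quotient of $i_P(\tau)$, so that $\tau$ occurs in $r_{P^-}(\widehat{\pi}_y)$. The Aubert involution preserves cuspidal support and exchanges $r_P$ with $r_{P^-}$ \cite{Aub}. So $\widehat{\tau}$ occurs in $r_P(\pi_y)$, and $\sigma_{\widehat{\tau}}=\sigma_\tau$. Now \eqref{eq:WD} and Lemma~\ref{lem:dense} give the claim about $\mathfrak{l}_\rho$.
\end{proof}

\subsection{Elliptic parameters and parameters of Arthur type}

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}(2)]
The purity argument is the one used in \cite[Section~3]{GHS}. The irreducible constituents of $\Ad\circ\rho$ are pure \cite{LLaf}. Their weights define a $\rho$-stable grading of the Lie algebra $\g$, which comes from a torus centralizing $\rho$. If $\rho$ is elliptic, this grading is trivial, so $\Ad\circ\rho$ is pure of weight $0$. By \cite[Th\'eor\`eme~1.8.4]{Del}, the map $\ad(N)\colon\g^{\sigma}\to\g(\omega)$ is surjective. So the orbit of $N$ is open in $\g(\omega)$. By part (1), it is the orbit of $e(\pi_y)$.
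\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}(3)]
If $\ad(n)$ has Jordan blocks of sizes $m_i$, then $\|n\|^2=\sum_i(m_i^3-m_i)/3$. This is monotone for the dominance order, and hence for the closure order. Let $\xi\in\mathfrak{l}_\rho$ be the nilpotent element of Arthur's $SL_2$. Part (1) gives
\[
\|N\|\le\|e(\pi_y)\|,\qquad\|\xi\|\le\|e(\widehat{\pi}_y)\|.
\]
We compute the sum of the squares of the weights of $\sigma(\Frob_y)$ on $\g$ in two ways. Apply \cite[Th\'eor\`eme~1.8.4]{Del} to $\psi|_W$ on the multiplicity spaces of Arthur's $SL_2$. This shows that the sum is $\|N\|^2+\|\xi\|^2$. Using $\varphi_{\widehat{\pi}_y}$ instead, the sum is $4\|\nu(\widehat{\pi}_y)\|^2+\|e(\widehat{\pi}_y)\|^2$. Hence $\|N\|\ge2\|\nu(\widehat{\pi}_y)\|$.

If $N=0$, then $\nu(\widehat{\pi}_y)$ is central. The central character has finite order, so $\widehat{\pi}_y$ is tempered.
\end{proof}

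\begin{remark}
Arthur's conjectures predict more: $\rho$ should always be of Arthur type, and $\pi_y$ should belong to the packet of $\psi|_{W_y\times SL_2}$. We prove neither statement, and we do not treat nonsplit groups. Theorem~\ref{thm:main} gives, unconditionally, the constraint on Jacquet modules that one expects from membership in that packet.
\end{remark}

\end{document}
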